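# Random sequential adsorption in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that random sequential adsorption of spheres in $\mathbb R^d$ has density $2^{-d}(\log(1+t)+o(1))$ at all times $t\le (cd/\log d)^{d/2}$. Its saturation density is therefore at least $(\frac12-o(1))\,d\log d\,2^{-d}$, which disproves the proposed scaling $d\,2^{-d}$. For discrete models we follow the process to the end. The jamming density of the parking process on $\mathbb Z^d$ is $(\log 2d+o(1))/2d$. Random greedy codes, apart from binary codes of even distance, have exactly the Gilbert–Varshamov rate, and we find their expected size asymptotically.

## 1. Introduction

In random sequential adsorption (RSA), particles arrive at random positions and are kept if they conflict with no particle kept earlier. The process is also called the parking process or the random greedy algorithm. Penrose [P] and Ritchie [R] established its infinite-volume jamming limit. The basic problem is to find the density. We address it in high dimensions.

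### Spheres

Let $B$ be the unit ball of $\mathbb R^d$. Centres of spheres of diameter 1 arrive as a space-time Poisson process of intensity $1/\mathrm{vol}(B)$. Let $\phi_d(t)$ be the fraction of space covered by accepted spheres at time $t$.

Saturation gives $\phi_d(\infty)\ge2^{-d}$. Torquato, Uche and Stillinger [TUS] proposed the scaling $(c_1+c_2d)2^{-d}$. Zhang and Torquato [ZT] raised $d\log d\,2^{-d}$ as an alternative, and the survey [T] leaves both possibilities open.

Campos, Jenssen, Michelen and Sahasrabudhe [CJMS] constructed packings of density $(\frac12-o(1))d\log d\,2^{-d}$ by a different process, whose conflict graph is made regular again after every round. As noted in [G], their theorem does not determine the density of RSA. Denser packings are now known [K]; our subject is the process itself.

**Theorem 1.** *Uniformly for $0\le t\le t_d:=\big(d/(1000\log d)\big)^{d/2}$,*
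$$2^d\phi_d(t)=\log(1+t)+O(1/d).$$
*In particular, for large $d$,*
$$\phi_d(\infty)\ \ge\ \frac{d\,(\log d-\log\log d-7)}{2^{d+1}}.$$

### Lattices

For nearest-neighbour exclusion on $\mathbb Z^d$, Shearer's argument for triangle-free graphs [S] gives jamming density at least $(1-o(1))\log(2d)/2d$. Sharp results are known for graphs of large girth and other locally tree-like graphs [GG, KMMS]. I know of no earlier upper bound of this order on $\mathbb Z^d$.

**Theorem 2.** *Fix $\nu\ge1$. Run the parking process on $\mathbb Z^d$ or $\{0,1\}^d$, with sites in conflict when their $\ell^1$ distance is at most $\nu$. Let $D$ be the number of sites in a ball of radius $\nu$. As $d\to\infty$, the jamming density is $(\log D+o(1))/D$. In particular, Ritchie's constant for nearest-neighbour exclusion on $\mathbb Z^d$ is*
$$\rho_d=\frac{\log(2d)+o(1)}{2d}.$$

### Codes

Scan the words of length $m$ over $q$ letters in random order, keeping each word at distance greater than $\nu$ from all words already kept. This is random sequential coding [IS]. If $D$ is the size of a Hamming ball of radius $\nu$, the output has at least $q^m/D$ words, the Gilbert–Varshamov bound. Binary codes larger by a factor of order $\log D$ exist [JV]. I know of no earlier proof that the random greedy code is not exponentially larger.

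**Theorem 3.** *Fix $q\ge2$ and $\delta>0$. Suppose $\delta\le\nu/m\le1-1/q-\delta$, with $\nu$ even if $q=2$. The expected size of the random greedy code is*
$$\frac{q^m}{D}\big(\log D+O(1/m)\big).$$

By Markov's inequality, its rate is the Gilbert–Varshamov rate up to $o(1)$, with high probability.

**What is not proved.** I expect the constant $\frac12$ for $\phi_d(\infty)$ to be sharp. Theorem 1 is two-sided only up to time $t_d$, and I do not prove a matching upper bound at $t=\infty$ in the continuum.

**Method.** The usual differential-equation method amplifies errors by a factor of order $1+t$, which is far too large here. We instead estimate, backwards in time, the effect of one accepted particle on a future degree. These effects satisfy an energy inequality with only bounded loss, provided the conflict matrix of the available set is almost positive semidefinite. We show that the process preserves this property. The idea is in the spirit of Bakry–Émery calculus; positive definiteness plays a similar role for equilibrium dynamics in [KKO].

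## 2. Two theorems on finite graphs

Give every vertex of a finite graph $G$ an independent rate-one Poisson clock. Write $B_x$ for the closed neighbourhood of $x$. Initially every vertex is available. When an available vertex $z$ rings, it is accepted and the available set $A$ becomes $A\setminus B_z$.

Let $A_t$ and $I_t$ be the available and accepted sets at time $t$, and put
$$g(G)=\mathbb E|I_\infty|,\qquad V_t(x)=|B_x\cap A_t|,\qquad C_t(x,y)=|B_x\cap B_y\cap A_t|.$$
The process $(A_t)$ has filtration $(\mathcal F_t)$ and generator $\mathcal LF(A)=\sum_{z\in A}(F(A\setminus B_z)-F(A))$.

Now let $G$ be vertex-transitive with $n$ vertices. Define
$$D=|B_x|,\qquad \ell=\log n,\qquad K(x,y)=\mathbf 1\{y\in B_x\},\qquad L_t=\frac{D}{1+Dt},$$
$$S_x(\kappa)=\{y:|B_x\cap B_y|>\kappa D\},\qquad b=|S_x(\ell^{-10})|.$$
Thus $L_t'=-L_t^2$ and $\int_0^tL_s\,ds=\log(D/L_t)$. Our hypothesis is
$$\mathbf H(\kappa):\qquad \lambda_{\min}(K)\ge-\kappa D,\qquad S_x(\kappa)\subseteq B_x,\qquad |S_x(\kappa)|\le\kappa D.$$
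It remains true when $\kappa$ increases. Throughout, $n$ is sufficiently large.

**Theorem 4.** *Assume $\mathbf H(\kappa)$ with $\kappa\le\ell^{-24}$. If $T\ge0$ and $L_T\ge b\ell^{10}/\kappa$, then*
$$\mathbb E|I_T|=\frac nD\big(\log(1+DT)+O(1/\ell)\big).$$

**Theorem 5.** *Fix $\gamma\in(0,\frac12]$ and put $\kappa_*=\exp(-\log^4(b\ell))$. Assume $\mathbf H(\kappa_*)$, that $|S_x(\kappa_*)|\le\kappa_*D^{\gamma/2}$, and that $|B_x\cap B_y|\le(1-\gamma)D$ for all $x\ne y$. Then*
$$g(G)=\frac nD\big(\log D+O_\gamma(1/\ell)\big).$$

## 3. Proof of Theorem 4

Set
$$\eta=\ell^{-2},\qquad \xi=\ell^9\sqrt\kappa\le\ell^{-3},\qquad S_x=S_x(\kappa).$$
For $t\le T$ we have $\kappa L_t\ge1$, $\int_0^tL_s\,ds\le\ell$ and $(D/L_t)^\eta\le e^{1/\ell}$. Also $\kappa\ge1/n$ and $T\le1$. Write $K_A$ for the principal submatrix of $K$ on $A$.

Call a time $t$ *regular* if:

- **(R1)** $|V_t(x)-L_t|\le\eta L_t$ for all $x\in A_t$.
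- **(R2)** $C_t(x,y)\le e^{4/\ell}\max\{|B_x\cap B_y|/D,\kappa\}L_t$ and $|S_x\cap A_t|\le2\kappa L_t$ for all $x,y$.
- **(R3)** Every eigenvalue of $K_{A_t}$ is at least $-\xi L_t$.

Let $\sigma$ be the infimum of the irregular times, and $\tau$ the infimum of the times at which (R1) fails. Splitting according to whether $y\in S_x$, we see that (R1) and (R2) imply
$$\sum_{y\in B_z\cap A_t}C_t(x,y)\le8\kappa L_t^2\qquad(x,z\in A_t).\tag{1}$$

### 3.1 Codegrees and the least eigenvalue

**Lemma 6.** *With probability at least $1-e^{-\ell^6/2}$, (R2) and (R3) hold with strict inequality for all $t\le\tau\wedge T$.*

*Proof.* Let $k=\lceil\ell^7\rceil$ and $\alpha=\ell^{-10}$. We use $(1-y)^k\le1-ky+k^2y^2/2$ for $y\in[0,1]$.

**Codegrees.** The variance computation here follows [CJMS]. Let $\tau'$ be the infimum of the times at which $C_t(x,y)>2\alpha L_t$ for some $x$ and some $y\notin S_x(\alpha)$.

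Fix a vertex set $U$ and let $X_t=|U\cap A_t|$. Accepting $z\in A_t$ decreases $X_t$ by $j_z=|U\cap A_t\cap B_z|$. If $t<\tau\wedge\tau'$ and $X_t\ge b/\alpha$, then
$$\sum_zj_z=\sum_{u\in U\cap A_t}V_t(u)\ge(1-\eta)L_tX_t,$$
$$\sum_zj_z^2=\sum_{u,v\in U\cap A_t}C_t(u,v)\le2\alpha L_tX_t^2+2bL_tX_t\le4\alpha L_tX_t^2.$$
Since $2k\alpha\le\eta$, we get $\mathcal LX^k\le-k(1-2\eta)L_tX^k$. Hence $X_t^k(D/L_t)^{k(1-2\eta)}$, stopped at $\tau\wedge\tau'\wedge T$ or when $X_t<b/\alpha$, is a supermartingale. By the maximal inequality, outside probability $e^{-k/\ell}$,
$$X_t\le\max\{e^{3/\ell}|U|L_t/D,\ b/\alpha\}\qquad(t\le\tau\wedge\tau'\wedge T).$$
Apply this to all the sets $B_x\cap B_y$ and $S_x$, noting that $b/\alpha\le\kappa L_t\le\alpha L_t$. It shows that $\tau'>\tau\wedge T$, and it gives (R2) strictly.

**Least eigenvalue.** Put $\theta=\ell^6\sqrt\kappa$. Using the positive part of a symmetric matrix, define
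$$N=\Big(-\frac{K_A}{\theta L_t}-I\Big)_+,\qquad Y_t(A)=\operatorname{tr}N^k.$$
Suppose that $A=A_t$ satisfies (R1) and (R2). Let $\Pi$ be the orthogonal projection onto the range of $N$. For $z\in A$, let $P_z$ be the coordinate projection onto $B_z\cap A$. We have $\Pi\preceq K_A^2/(\theta L_t)^2$, and the entries of $K_A^2$ are the numbers $C_t(x,y)$. Thus (1) gives
$$\|\Pi P_z\Pi\|=\|P_z\Pi P_z\|\le8\kappa/\theta^2\le\eta/k.$$

Restrict the inequality $-K_A/(\theta L_t)-I\preceq N$ to $A\setminus B_z$. Monotonicity of eigenvalues gives
$$Y_t(A\setminus B_z)\le\operatorname{tr}\big((I-P_z)N(I-P_z)\big)^k=\operatorname{tr}\big(N^{1/2}(I-\Pi P_z\Pi)N^{1/2}\big)^k.$$
The Lieb–Thirring inequality [LT] states that $\operatorname{tr}(N^{1/2}MN^{1/2})^k\le\operatorname{tr}(N^kM^k)$ for positive semidefinite $M,N$. Therefore
$$Y_t(A\setminus B_z)\le\operatorname{tr}\big(N^k(I-\Pi P_z\Pi)^k\big)\le Y_t(A)-k(1-\eta)\operatorname{tr}(N^kP_z).$$
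Since $\sum_{z\in A}P_z\succeq(1-\eta)L_tI$, it follows that $\mathcal LY\le-k(1-2\eta)L_tY$.

Also $\partial_tY=kL_t(Y+\operatorname{tr}N^{k-1})$. Using $y^{k-1}\le\eta y^k+\eta^{1-k}$ for $y\ge0$, we obtain
$$(\partial_t+\mathcal L)Y\le3k\eta L_t\,(Y+n\eta^{-k}).$$
So $(Y_t+n\eta^{-k})(L_t/D)^{3k\eta}$ is a supermartingale until (R1) or (R2) fails. Moreover $Y_0=0$ by $\mathbf H(\kappa)$. Outside probability $2^{-k}$, up to that stopping time and time $T$,
$$\|N\|\le2e^{3/\ell}n^{1/k}/\eta\le3/\eta.$$
As $\theta(1+3/\eta)<\xi$, this gives (R3) strictly. The total failure probability is at most $(n^2+n)e^{-\ell^6}+2^{-k}$. ∎

### 3.2 Degrees

This is the main step.

**Lemma 7.** *Let $t\le T$ and suppose that $p:=\mathbb P(\sigma\le t)\le n^{-20}$. With probability at least $1-n^{10}p-e^{-\ell^6}$,*
$$|V_t(x)-L_t|\le C_0\xi L_t\quad\text{for all }x\in A_t,\tag{2}$$
*where $C_0$ is an absolute constant.*

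*Proof.* Fix $x$. Let $\mathbb Q$ denote probability and expectation for the process with the clocks in $B_x$ switched off. Vertices of $B_x$ can still be removed from $A_s$, but $x$ cannot. Comparing densities of paths gives, for bounded stopping times $\varsigma$ and $E\in\mathcal F_\varsigma$,
$$\mathbb P(E,\ x\in A_\varsigma)=\mathbb Q\Big[\mathbf 1_E\exp\Big(-\int_0^\varsigma V_s(x)\,ds\Big)\Big].\tag{3}$$
In particular, $\mathbb Q(E)\le n^2\,\mathbb P(E)$ when $\varsigma\le\sigma\wedge T$. Thus $\mathbb Q(\sigma\le t)\le n^2p$.

With $\inf\emptyset=\infty$, define
$$\sigma_1=\inf\{s\le t:\mathbb Q(\sigma\le t\mid\mathcal F_s)>n^{-3}\},$$
$$\sigma_2=\inf\{s\le t:\mathbb Q(\sigma_1\le t\mid\mathcal F_s)>n^{-4}\}.$$
For $s\le t$, the inequality $s<\sigma_2$ implies $s<\sigma_1$, which implies $s<\sigma$. Two applications of Doob's inequality give $\mathbb Q(\sigma_2\le t)\le n^9p$.

**Step 1: the response equation.** Write $A^\circ=A\setminus B_x$ and $V^\circ(z)=|A^\circ\cap B_z|$, and let $\mathcal L^\circ$ be the generator under $\mathbb Q$. Define
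$$f_s(A)=\mathbb Q[V_t(x)/L_t\mid A_s=A],\qquad R_s(A,z)=f_s(A\setminus B_z)-f_s(A)\quad(z\in A^\circ).$$
Set $R_s(A,z)=0$ for $z\notin A^\circ$. Always $|R|\le n$.

Subtract the backward equations $\partial_sf=-\mathcal L^\circ f$ at $A\setminus B_z$ and at $A$. For $z\in A^\circ$ this gives
$$\partial_sR(A,z)+\sum_{y\in A^\circ\setminus B_z}\big(R(A\setminus B_y,z)-R(A,z)\big)=\sum_{y\in A^\circ\cap B_z}R(A,y).$$
Accepting a vertex $y\in A^\circ\cap B_z$ sets $R(z)$ to zero. Hence
$$(\partial_s+\mathcal L^\circ)R(z)=(K_{A^\circ}R)(z)-V^\circ(z)R(z).\tag{4}$$
In the same way, convexity of the square gives
$$(\partial_s+\mathcal L^\circ)R(z)^2\ge2R(z)(K_{A^\circ}R)(z)-V^\circ(z)R(z)^2.$$

**Step 2: the energy estimate.** Put $\Gamma_s=\sum_zR_s(A_s,z)^2\le n^3$. Sum the last inequality over $z$. Before time $\sigma$, (R1) and (R3) give
$$(\partial_s+\mathcal L^\circ)\Gamma\ge-(1+\eta+2\xi)L_s\Gamma\ge-(1+2\eta)L_s\Gamma.$$
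So $L_s^{-1-2\eta}\Gamma_s$, stopped at $\sigma\wedge t$, is a submartingale.

At the final time, $R_t(z)=-C_t(x,z)/L_t$ for $z\in A_t^\circ$. Such $z$ lie outside $S_x$. On $\{\sigma>t\}$ we therefore have
$$|R_t(z)|\le2\kappa,\qquad\sum_z|R_t(z)|\le L_t^{-1}\sum_{y\in B_x\cap A_t}V_t(y)\le2L_t,$$
and so $\Gamma_t\le4\kappa L_t$. Optional stopping yields, for $s\le t$ with $s<\sigma_1$,
$$\Gamma_s\le(L_s/L_t)^{1+2\eta}(4\kappa L_t+1)\le10\kappa L_s.\tag{5}$$

**Step 3: the size of a jump.** By Cauchy–Schwarz and (5), $|(K_{A^\circ}R_u)(z)|\le5\sqrt\kappa L_u$ for $u<\sigma_1$ and $z\in A_u^\circ$.

Fix $s\le t$ with $s<\sigma_2$, and $z\in A_s^\circ$. Put $W_u=\exp\int_s^uV^\circ_v(z)\,dv$. Then $W_u\mathbf 1\{z\in A_u\}$ is a martingale starting at 1, and it is at most $n^2$ up to time $\sigma\wedge t$. By (4), with $\varsigma=\sigma_1\wedge t$,
$$R_s(z)=\mathbb Q\Big[W_\varsigma R_\varsigma(z)-\int_s^\varsigma W_u\mathbf 1\{z\in A_u\}(K_{A^\circ}R_u)(z)\,du\ \Big|\ \mathcal F_s\Big].$$
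Split the first term according to whether $\sigma_1>t$. We obtain
$$|R_s(z)|\le2\kappa+n^3n^{-4}+5\ell\sqrt\kappa\le6\ell\sqrt\kappa.$$

**Step 4: concentration.** The martingale $f_s(A_s)$, stopped at $\sigma_2\wedge t$, has jumps of size at most $6\ell\sqrt\kappa$. By (5), its predictable quadratic variation $\int\Gamma_s\,ds$ is at most $10\kappa\ell$. Put $v(t)=\mathbb Q[V_t(x)]$. Freedman's inequality gives
$$\mathbb Q\big(|V_t(x)-v(t)|>\xi L_t\big)\le n^9p+2\exp\Big(-\frac{\xi^2}{20\kappa\ell+4\ell\xi\sqrt\kappa}\Big)\le n^9p+e^{-\ell^7}.$$
By transitivity, $v(t)$ does not depend on $x$. The argument applies equally at every earlier time. So (3) and a union bound give, for each $s\le t$,
$$\mathbb P\big(\exists y\in A_s:\ |V_s(y)-v(s)|>\xi L_s\big)\le n^{10}p+e^{-\ell^6}.\tag{6}$$

**Step 5: the mean.** We have
$$v'(s)=-\mathbb Q\Big[\sum_{y\in B_x\cap A_s}\big(V_s(y)-C_s(x,y)\big)\Big].$$
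By (3) and (6), with $\mathbb Q$-probability at least $1-n^{-4}$ we have $\sigma>s$ and every available degree is within $\xi L_s$ of $v(s)$. In particular $v(s)=(1+O(\eta))L_s$. On this event, (1) shows that the sum equals $v(s)^2(1+O(\xi))$. Off it, the sum is at most $n^2$.

Hence $(1/v)'=1+O(\xi)$. Since $v(0)=D$, we get $v(t)=(1+O(\xi))L_t$. Together with (6), this proves the lemma. ∎

### 3.3 Closing the argument

Choose $0=t_0<\dots<t_J=T$ with $L_{t_j}/L_{t_{j+1}}\le e^{\eta/10}$ and $J\le11\ell^3$. Let $p_j=\mathbb P(\sigma\le t_j)$, so $p_0=0$.

Suppose that $\sigma>t_j$ and that (2) holds at $t_j$. Degrees only decrease, so the upper bound in (R1) holds strictly on $[t_j,t_{j+1}]$. A vertex $x$ that remains available loses at most
$$\sum_{z\in A_{t_j}\setminus B_x}C_{t_j}(x,z)\,\mathbf 1\{z\text{ rings in }(t_j,t_{j+1}]\}$$
neighbours. Given $\mathcal F_{t_j}$, the summands are independent, each is at most $2\kappa L_{t_j}$, and the mean of the sum is at most $\eta L_{t_j}/4$. By Chernoff's bound, the sum is at most $\eta L_{t_j}/2$ outside probability $e^{-\eta/(24\kappa)}$. When this holds for all $x$, the lower bound in (R1) is also strict on the interval.

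Lemmas 6 and 7 now give
$$p_{j+1}\le2n^{10}p_j+e^{-\ell^5}\qquad\text{whenever }p_j\le n^{-20}.$$
Since $J(2n^{10})^J=e^{O(\ell^4)}$, induction yields
$$\mathbb P(\sigma\le T)\le e^{-\ell^4},\qquad \mathbb P\big((2)\text{ fails at time }t\big)\le e^{-\ell^3}\quad(t\le T).\tag{7}$$

Let $a(t)=\mathbb E|A_t|$. Then
$$a'(t)=-\mathbb E\sum_{x\in A_t}V_t(x)=-(1+O(\xi))L_ta(t)+O(n^2e^{-\ell^3}),$$
so
$$\mathbb E|A_t|=\frac{nL_t}{D}\big(1+O(\xi\ell)\big).\tag{8}$$
Finally, $\mathbb E|I_T|=\int_0^Ta(t)\,dt$ and $\xi\ell^2\le1/\ell$. This proves Theorem 4. ∎

## 4. Locality and trees

We use Ritchie's armour argument [R]. The fate of a vertex is determined by the paths starting at it along which ringing times decrease. If degrees are at most $\Delta$, such a path with $j$ steps exists with probability at most $\Delta^j/j!$. Hence the process is defined on infinite graphs of bounded degree, and acceptance probabilities are continuous under local convergence.

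This argument needs a radius of order $\Delta$. We reduce the radius to $O(\log^2\Delta)$. The next two lemmas are variants of results in [CHK] and [FN], respectively.

**Lemma 8.** *For every finite graph $H$ and vertex $v$, $|g(H)-g(H-v)|\le1$.*

*Proof.* Condition on the first vertex to ring in each graph, and subtract:
$$|H|\big(g(H)-g(H-v)\big)=1+\big[g(H-B_v)-g(H-v)\big]+\sum_{z\notin B_v}\big[g(H-B_z)-g(H-B_z-v)\big].$$
By induction on $|H|$, the right side has absolute value at most $1+(|B_v|-1)+(|H|-|B_v|)=|H|$. ∎

**Lemma 9.** *For large $\Delta$ there are $r=O(\log^2\Delta)$ and a $[0,1]$-valued function $\psi$ of rooted graphs with the following property. For every finite graph $H$ of maximum degree at most $\Delta$,*
$$\Big|g(H)-\sum_{x\in H}\psi(H_{x,r})\Big|\le\Delta^{-10}|H|,$$
*where $H_{x,r}$ is the induced ball of radius $r$ about $x$.*

*Proof.* Let $k=\lceil20\log\Delta\rceil$. Put $u_0=0$ and $u_j=1.1^{j-1}/(10\Delta)$ for $1\le j\le J$, where $J=O(\log\Delta)$ is least with $u_J\ge k$.

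A *chain* in the window $(u_{j-1},u_j]$ is a $k$-step path whose vertices are available at its start, all ring in the window, and have decreasing first ringing times there. Call $x$ *deep* in this window if a chain starts in $B_x$. Modify the process by deleting the deep vertices from the available set at the end of each window.

Whether $x$ is deep is determined by the starting state and the clocks within distance $k+1$. If $x$ is not deep, the same data determine its status at the end of the window. Put $r=J(k+1)$. Then the probability that $x$ is accepted in a window in which it is not deep is a function $\psi(H_{x,r})$.

We now count chains. In the modified process,
$$h\,\mathbb E\big[V_{a+h}(x)\mathbf 1\{x\in A_{a+h}\}\mid\mathcal F_a\big]\le\mathbb E\Big[\int_a^{a+h}V_s(x)\mathbf 1\{x\in A_s\}\,ds\ \Big|\ \mathcal F_a\Big]\le1,$$
because the integrand is the rate at which $x$ is removed by a ring. Apply this successively at times $0,h,\dots,(k-1)h$ with $h=u/k$, each time to the last vertex of a walk. The expected number of $k$-step walks in $A_u$ is therefore at most $|H|(k/u)^k$.

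So the expected number of chains in a window $(u,1.1u]$ is at most
$$|H|(k/u)^k(u/10)^k/k!\le3^{-k}|H|.$$
The degree bound gives the same estimate for the first window. The expected total number of deep vertices is thus at most $J(\Delta+1)3^{-k}|H|$.

By Lemma 8, each deletion changes the conditional expected final size by at most 1. The sum of the $\psi$ omits only acceptances of deep vertices and acceptances after time $u_J$. The total error is at most $\big(2J(\Delta+1)3^{-k}+e^{-k}\big)|H|\le\Delta^{-10}|H|$. ∎

Let $\bar g(H)$ be the average, over $x\in H$, of the probability that a lift of $x$ is accepted in the universal cover of its component. Every finite graph has finite covers of arbitrarily large girth. Applying Lemma 9 to $H$ and to these covers gives
$$\big|g(H)-|H|\bar g(H)\big|\le2\Delta^{-10}|H|+\#\{x:H_{x,r}\text{ is not a tree}\}.\tag{9}$$

Nearly regular degrees alone do not determine $\bar g$ accurately enough. We use the least eigenvalue again.

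**Lemma 10.** *Let $L$ be large and $L^{-1/2}\le\zeta\le1/\log L$. Suppose all degrees of $H$ lie in $[(1-\zeta)L,(1+\zeta)L]$ and all adjacency eigenvalues are at least $-\zeta L$. Then*
$$\bar g(H)=\frac{\log(1+L)}L\big(1+O(\sqrt\varepsilon+\varepsilon)\big),\qquad\varepsilon=\zeta(\zeta^2L)^{C}\log L,$$
*where $C$ is an absolute constant.*

*Proof.* In this proof $C$ and $c$ denote absolute constants that may change from line to line. Order the vertices of the universal cover by independent uniform labels in $[0,1]$. For an edge $xy$, let $a_{xy}(u)$ be the probability that $x$ is accepted with label at most $u$ when $y$ is deleted. Let $p_x(u)$ be the probability that $x$ is accepted, given that its label is $u$. These depend only on the projections to $H$. Independence of branches gives
$$p_x=\prod_{y\sim x}(1-a_{yx}),\qquad \frac{da_{xy}}{du}=\frac{p_x}{1-a_{yx}}.$$
Put $s=\log(1+Lu)$ and $f_x=e^sp_x$. Then $f_x(0)=1$ and, with dots denoting $d/ds$,
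$$\dot a_{xy}=\frac{f_x}{L(1-a_{yx})},\qquad \frac{\dot f_x}{f_x}=1-\frac1L\sum_{y\sim x}\frac{f_y}{(1-a_{xy})(1-a_{yx})}.\tag{10}$$

**A pointwise bound.** Let $E=\max_x|\log f_x|$. While $E\le1$, (10) gives $a_{xy}\le\zeta$ and $\dot E\le E+E^2+C\zeta$. Then $w=E+C\zeta$ satisfies $\dot w\le w+w^2$, so $w/(1+w)\le C\zeta e^s$. Hence $E\le1$ as long as $e^s\le c/\zeta$.

Afterwards we use $\dot f_x\le f_x$. Integrating the first equation of (10) then shows that, for all $s\le\log(1+L)$,
$$f_x\le C(1+\zeta e^s),\qquad a_{xy}\le C\zeta.\tag{11}$$

**An entropy bound.** Let $\langle\cdot\rangle$ denote the average over vertices, and let $M$ be the adjacency matrix divided by $L$. Put
$$h=f-1,\qquad \Lambda=\langle f-1-\log f\rangle.$$
Then $\Lambda\ge c\langle\min(h^2,|h|)\rangle$, so $\langle|h|\rangle\le C(\sqrt\Lambda+\Lambda)$.

By (10) and (11), $\dot f/f=1-Mf-\omega$ with $0\le\omega\le C\zeta Mf$. Since $h\ge-1$ and $|M1-1|\le\zeta$,
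$$\dot\Lambda=\langle h\dot f/f\rangle\le-\langle h\,Mh\rangle+C\zeta(1+\Lambda).$$
We bound the first term in two ways. The eigenvalue hypothesis and (11) give
$$-\langle h\,Mh\rangle\le\zeta\langle h^2\rangle\le C\zeta(1+\zeta e^s)\Lambda.$$
Also $h_+(x)h_-(y)\le\min(h_+^2,h_+)(x)+h_-(y)^2$, because $h_-\le1$. This gives
$$-\langle h\,Mh\rangle\le2\langle h_+Mh_-\rangle\le C\Lambda.$$
Consequently
$$\dot\Lambda\le C\big(\zeta+\min(1,\zeta^2e^s)\big)\Lambda+C\zeta.$$
The integral of $\zeta+\min(1,\zeta^2e^s)$ over $[0,\log(1+L)]$ is at most $\log(\zeta^2L)+O(1)$. Gronwall's inequality gives $\Lambda=O(\varepsilon)$. The lemma follows from
$$\bar g(H)=\int_0^1\langle p\rangle\,du=\frac1L\int_0^{\log(1+L)}\langle f\rangle\,ds.\qquad∎$$

## 5. Proof of Theorem 5

Put $\beta=b\ell$ and $\kappa=\beta^{-M_0}$, where $M_0\ge24$ is a large absolute constant. For large $n$ we have $\kappa\ge\kappa_*$, so $\mathbf H(\kappa)$ holds.

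Let $L=b\ell^{10}/\kappa$. Since $x\in S_x(\kappa_*)$, we have $D\ge1/\kappa_*\ge L$. Choose $T$ with $L_T=L$, and let $H=G[A_T]$. By Theorem 4 and the Markov property,
$$g(G)=\frac nD\big(\log(D/L)+O(1/\ell)\big)+\mathbb E\,g(H).\tag{12}$$

By (7), outside probability $2e^{-\ell^3}$ we have $\sigma>T$ and $H$ satisfies the hypotheses of Lemma 10 with $\zeta=(C_0+2)\xi$. Here
$$\zeta\le\beta^{10-M_0/2},\qquad 1\le\zeta^2L\le\beta^{29}.$$
The second bound does not involve $M_0$. So for $M_0$ large enough, Lemma 10 gives
$$|H|\,\bar g(H)=\frac{|H|}{L}\big(\log L+O(1/\ell)\big).\tag{13}$$

We will apply (9) with $\Delta=2L$, so that $r=O(\log^2\beta)$. It remains to count short cycles in $H$.

For a vertex set $U$, write $B_U=\bigcup_{u\in U}B_u$. The process
$$\mathbf 1\{U\subseteq A_t\}\exp\int_0^t|A_s\cap B_U|\,ds$$
is a martingale. Hence, if $|A_s\cap B_U|\ge\lambda L_s$ whenever $s$ is regular and $U\subseteq A_s$, then
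$$\mathbb P(U\subseteq A_T,\ \sigma>T)\le(L/D)^\lambda.$$
All counts below are restricted to the event $\{\sigma>T\}$.

Call distinct vertices $x,y$ *close* if $y\in S_x(\kappa_*)$. For any two distinct vertices, (R1) and (R2) allow $\lambda=1+\gamma/2$. The expected number of close pairs in $H$ is therefore at most
$$n\kappa_*D^{\gamma/2}(L/D)^{1+\gamma/2}\le(n/D)\kappa_*L^2.$$

Let $3\le k\le2r+1$. The graph $G$ has at most $n\kappa_*D^{k-1}$ cycles of length $k$ with no close pair, since there are at most $\kappa_*D$ choices for the last vertex. For such a cycle, inclusion–exclusion allows $\lambda=k(1-\eta)-k^2\kappa\ge k(1-2\eta)$. It therefore survives with probability at most $(2L/D)^k$. The expected number of these cycles in $H$ is at most $(n/D)\kappa_*(2L)^k$.

If $H_{x,r}$ is not a tree, it contains a close pair or one of these cycles. The expected number of such $x$ is thus at most
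$$\frac nD\,\kappa_*(2L)^{O(r)}=\frac nD\exp\big(-\log^4\beta+O(\log^3\beta)\big)\le\frac n{D\ell}.$$
Combining this with (8), (9) and (13) gives $\mathbb E\,g(H)=(n/D)(\log L+O(1/\ell))$. Substituting in (12) completes the proof. ∎

## 6. Spheres: proof of Theorem 1

**Discretisation.** First replace $\mathbb R^d$ by the torus of side $d^d$. Up to time $t_d$, the probability that an arrival starts a time-decreasing path of $k$ conflicts is at most $t_d^k/k!$. Taking $k=\lfloor d^d/4\rfloor$ shows that the replacement changes $2^d\phi_d(t)$ by $o(1/d)$.

Next round all arrivals to the grid of mesh $h=1/\lceil e^{d^3}\rceil$. Let $G$ join grid points at distance at most 1. It is vertex-transitive, with
$$\ell\sim d^4,\qquad Dh^d=\mathrm{vol}(B)\big(1+O(d^{3/2}h)\big).$$
The number of arrivals by time $t_d$ is Poisson with mean $e^{O(d^2\log d)}$. Rounding changes a conflict only if two arrivals are at distance within $h\sqrt d$ of 1, which has probability $e^{-(1-o(1))d^3}$. By Cauchy–Schwarz, this event has negligible effect on the expected number accepted. Thus
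$$2^d\phi_d(t)=\frac Dn\,\mathbb E|I_T|+o(1/d),\qquad T=\frac{th^d}{\mathrm{vol}(B)}.$$
We verify $\mathbf H(\kappa)$ for $\kappa=\ell^{-24}\sim d^{-96}$.

**Codegrees.** Two unit balls with centres at distance $a$ intersect inside a ball of radius $\sqrt{1-a^2/4}$. Put $a_0=30\sqrt{(\log d)/d}$. Points at distance greater than $a_0$ have
$$|B_x\cap B_y|\le2e^{-da_0^2/8}D<\kappa D.$$
Hence $S_x(\kappa)\subseteq B_x$ and $b\le|S_x(\kappa)|\le2a_0^dD\le\kappa D$.

**Eigenvalues.** The Fourier transform of $\mathbf 1_B/\mathrm{vol}(B)$ is
$$\Omega(\omega)=\Gamma(d/2+1)(2/|\omega|)^{d/2}J_{d/2}(|\omega|).$$
The Bessel function $J_{d/2}$ is positive on $(0,d/2]$ and bounded by 1 in absolute value. Stirling's formula gives $\Omega\ge-O(\sqrt d)(2/e)^{d/2}$.

The eigenvalues of $K$ have the form $\lambda(\omega)=\sum_{v\in h\mathbb Z^d\cap B}e^{i\omega\cdot v}$ with $|\omega_j|\le\pi/h$. Integrating $e^{i\omega\cdot x}$ over the grid cells centred in $B$ gives
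$$\frac{h^d\lambda(\omega)}{\mathrm{vol}(B)}\prod_{j=1}^d\frac{\sin(h\omega_j/2)}{h\omega_j/2}=\Omega(\omega)+O(d^{3/2}h).$$
If $|\omega|\le1/h$, the product is at least $\frac12$. Otherwise the product is at least $(2/\pi)^d$, and $|\Omega(\omega)|\le\Gamma(d/2+1)(2h)^{d/2}\le h$. In both cases $\lambda(\omega)\ge-e^{-cd}D\ge-\kappa D$.

**The time range.** For $t\le t_d$ and large $d$,
$$1+DT\le1+2t_d\le a_0^{-d}/(2\ell^{34}).$$
Therefore $L_T\ge b\ell^{10}/\kappa$, and Theorem 4 gives the first assertion. The second follows from monotonicity in $t$ and $\log1000<7$. ∎

## 7. Lattices: proof of Theorem 2

The nearest-neighbour lattice is bipartite, so it violates the eigenvalue hypothesis. We pass to a small quotient that has the same local structure and satisfies it. As in [AR], the quotient is a random Cayley graph.

Let $S=\{v\in\mathbb Z^d:|v|_1\le\nu\}$, so $D=|S|=\Theta(d^\nu)$. For $v\ne0$,
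$$|S\cap(S+v)|=O(d^{\nu-1}).\tag{14}$$
Indeed, the intersection is empty unless $|v|_1\le2\nu$, and each of its points of norm $\nu$ has support meeting that of $v$.

Take $r=O(\log^2d)$ from Lemma 9 with $\Delta=D$. Choose a prime $p$ with $\log p\sim\log^4d$, and let $\pi:\mathbb Z^d\to\mathbb Z/p\mathbb Z$ be a uniformly random homomorphism. There are $e^{O(\log^3d)}=o(p)$ nonzero vectors of norm at most $(2r+1)\nu$. With probability $1-o(1)$, none lies in the kernel of $\pi$. In that case the Cayley graph $G$ generated by $\pi(S\setminus\{0\})$ has the same $r$-balls and codegrees as the conflict graph on $\mathbb Z^d$.

The nontrivial eigenvalues of $K$ are then $\lambda_\chi=\sum_{v\in S}\chi(\pi(v))$, where $\chi$ ranges over the nontrivial characters. Let $k=\lceil\log p\rceil$. Since $p>2k\nu$, the moment $\mathbb E\lambda_\chi^{2k}$ counts the $2k$-tuples from $S$ with sum zero.

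Every coordinate used in such a tuple is used by at least two of its vectors, so at most $k\nu$ coordinates are used. Hence
$$\mathbb E\lambda_\chi^{2k}\le d^{k\nu}(2k\nu+1)^{2k\nu}.$$
By Markov's inequality, outside probability $pe^{-2k}=o(1)$, all nontrivial eigenvalues satisfy
$$|\lambda_\chi|\le e\,d^{\nu/2}(2k\nu+1)^\nu\le d^{-1/3}D.$$

Fix $\pi$ with both properties. Then $\ell\sim\log^4d$. By (14), we have $b=1$, $\kappa_*=d^{-o(1)}$ and $S_x(\kappa_*)=\{x\}$. Theorem 5 applies with $\gamma=\frac12$ and gives $g(G)/p=(\log D+o(1))/D$.

By Lemma 9, the jamming density of every sufficiently large discrete torus differs from this by at most $2D^{-10}$. By the armour argument, these densities converge to the jamming density of $\mathbb Z^d$.

For $\{0,1\}^d$, use a random linear map $\mathbb F_2^d\to\mathbb F_2^{\lceil\log^4d\rceil}$. The same counts hold with sums taken modulo 2, and Lemma 9 applies directly to the conflict graph on $\{0,1\}^d$. ∎

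## 8. Codes: proof of Theorem 3

We verify the hypotheses of Theorem 5. Here $\ell=m\log q$ and $D\ge e^{cm}$. Constants may depend on $q$ and $\delta$.

**Codegrees.** Let $y$ have weight $j\ge1$, and let $z$ be uniform in $B_0$, with weight $w$. For $i\le\nu$, the ratio of the sizes of the spheres of radii $i-1$ and $i$ is at most $1-c$. Hence $\mathbb P(w\le\nu-i)\le Ce^{-ci}$ and $\mathbb P(w=\nu)\ge c$.

Among the coordinates in the support of $y$, let $X$ count those where $z$ is nonzero, and $Y$ those where $z$ agrees with $y$. Then
$$\operatorname{dist}(z,y)=w+j-X-Y.$$
Given $w$, the variable $X$ is hypergeometric. Given also $X$, the variable $Y$ is binomial with parameters $X$ and $1/(q-1)$. The mean of $j-X-Y$ given $w$ is at least $\delta j$. Hoeffding's inequalities and the tail bound for $w$ give
$$|B_0\cap B_y|\le Ce^{-cj}D.$$
For bounded $j$, the event $\{w=\nu,\ X=0\}$ has probability bounded below and forces $z\notin B_y$. So all distinct pairs have codegree at most $(1-\gamma)D$, for some fixed $\gamma>0$.

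It follows that $b=e^{O(\log^2m)}$ and $\log(1/\kappa_*)=O(\log^8m)$. The set $S_x(\kappa_*)$ lies in a ball of radius $O(\log^8m)$. It is therefore contained in $B_x$ and has size $e^{O(\log^9m)}\le\kappa_*D^{\gamma/2}$.

**Eigenvalues.** The eigenvalue of $K$ at a character of weight $j+1$ is the coefficient of $z^\nu$ in
$$(1-z)^j(1+(q-1)z)^{N-j},\qquad N=m-1.$$
This is a Krawtchouk polynomial. Let $k_j$ be its value divided by its value at $j=0$, which lies in $(0,D]$. It suffices to show that $k_j\ge-e^{-cm}$ for $0\le j\le N$.

The Krawtchouk recurrence is
$$(q-1)(N-j)k_{j+1}=\big((q-1)(N-j)+j-q\nu\big)k_j-jk_{j-1}.$$
For large $m$ we have $q\nu\le(1-\delta)(q-1)N$. Put $\epsilon=\delta^2/10$. Induction shows that $k_{j+1}\ge(\delta/2)k_j>0$ for $j\le\epsilon N$, since the recurrence gives
$$\frac{k_{j+1}}{k_j}\ge\delta-\Big(1+\frac2\delta\Big)\frac j{N-j}\ge\frac\delta2.$$
If $q=2$, then $k_{N-j}=(-1)^\nu k_j=k_j$, so $k_j$ is also positive for $j\ge(1-\epsilon)N$.

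For the remaining $j$, write $k_j=\mathbb E\,(-1/(q-1))^Z$, where $Z$ is the size of the intersection of a fixed $j$-subset with a uniform $\nu$-subset of $\{1,\dots,N\}$. A hypergeometric variable is distributed as a sum of independent Bernoulli variables [VM]. If their parameters are $p_i$, then
$$|k_j|=\prod_i\Big|1-\frac{q}{q-1}\,p_i\Big|.$$
This is at most $e^{-\mathbb EZ/2}$ if $q\ge3$, and at most $e^{-2\operatorname{Var}Z}$ if $q=2$. In the remaining ranges of $j$, these bounds are at most $e^{-cm}$.

Thus $\mathbf H(\kappa_*)$ holds, and Theorem 5 gives the result. ∎
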